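\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Derivations modulo compact operators on $W^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a $W^*$-algebra acting on a Hilbert space $H$ and let $K(H)$ be the ideal of compact operators. We prove that $H^2(\M,K(H))=0$, so that the Johnson--Parrott--Popa theorem holds in degree two with no restriction on $\M$. Consequently, a bounded linear map from $\M$ to $B(H)$ which obeys the Leibniz rule modulo compact operators is a compact perturbation of an inner derivation. For factors of type $II_1$ the result follows from an estimate in the Calkin algebra, which also yields an essential distance formula and a rigidity theorem for homomorphisms. Similar results hold for smooth bimodules, and in all degrees when no direct summand of $\M$ is a factor of type $II_1$.
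\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a $W^*$-algebra acting normally and unitally on a Hilbert space $H$, and let $K(H)$ be the ideal of compact operators in $B(H)$. By a theorem of Johnson and Parrott \cite{JP}, completed for factors of type $II_1$ by Popa \cite{Po}, every derivation of $\M$ into $K(H)$ has the form $[a,\cdot]$ with $a$ compact. Suppose now that a bounded linear map $\psi:\M\to B(H)$ is a derivation only up to compact errors, that is,
\begin{equation}\label{defect}
x\psi(y)-\psi(xy)+\psi(x)y\in K(H),\qquad x,y\in\M.
\end{equation}
Is there an operator $a$ such that $\psi(x)-[a,x]$ is compact for all $x\in\M$?

We show that there always is (Corollary \ref{calkin}). The expression in \eqref{defect} is a Hochschild $2$-cocycle, and the heart of the matter is to find a primitive for it with compact values. In other words, the problem is to decide whether the bounded cohomology group $H^2(\M,K(H))$ vanishes.

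In degree one, cohomology with values in ideals is well understood. Ber and Sukochev \cite{BS} used a commutator estimate to treat derivations of a $W^*$-algebra into any of its own ideals, and they recalled the general problem in which the derivation is defined only on a subalgebra. Semifinite versions of the Johnson--Parrott--Popa theorem are proved in \cite{KW,PR,BHLS,HS}. Galatan and Popa \cite{GP} extended that theorem from $K(H)$ to smooth bimodules.

In degree two the closest result is due to R\u{a}dulescu \cite{Ra}. He treated normal cocycles with compact values on countably decomposable finite algebras, under assumptions (property $\Gamma$, existence of a Cartan subalgebra) on the factors in the central decomposition. These assumptions exclude, for instance, the free group factors. Two recent preprints of OpenAI \cite{OA1,OA2} solve the similarity problem of Kadison and the cohomology conjecture of Kadison and Ringrose, so that $H^1(\M,B(H))=0$ and $H^n(\M,\M)=0$. Both results concern dual modules, in which primitives can be obtained as weak$^*$ limits. The ideal $K(H)$ is not closed under such limits.

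Our main result is the following. Here $\partial$ is the Hochschild coboundary, and a dot denotes the image in the Calkin algebra $Q(H)=B(H)/K(H)$.

\begin{theorem}\label{main}
There are constants $C$ and $C_n$ such that the following hold for every $W^*$-algebra $\M$ acting on $H$.
\begin{enumerate}[(i)]
\item Every bounded $2$-cocycle $\phi:\M\times\M\to K(H)$ equals $\partial\psi$ for a linear map $\psi:\M\to K(H)$ with $\|\psi\|\le C\|\phi\|$. In particular,
\[
H^2(\M,K(H))=0.
\]
\item If no direct summand of $\M$ is a factor of type $II_1$, then the same holds in every degree $n\geq1$, with the constant $C_n$.
\item If $\M$ is a factor of type $II_1$, then for every bounded linear map $\psi:\M\to B(H)$ there is $a\in B(H)$ such that
\begin{equation}\label{estimate}
\|a\|\le C\|\dot\psi\|,\qquad \|\dot\psi-\partial\dot a\|\le C\|\partial\dot\psi\|.
\end{equation}
\end{enumerate}
\end{theorem}

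No separability or normality is assumed. Consequences are collected in Section \ref{applications}. The method is explained in Section \ref{outline}, and Section \ref{proof} contains the proof.

The passage to small corners goes back to \cite{JP,Po}. On a corner we need norm estimates for primitives with values in $B(H)$ (Lemma \ref{uniform}). In degree one these follow from \cite{OA1}. In degree two the published results known to us require structural assumptions \cite{CES,CPSS}, so we give a complete proof, which covers both degrees. The idea of averaging a Hochschild cocycle along a random walk on the unitary group is taken from \cite{OA2}. Harmonic cocycles appeared earlier in the bounded cohomology of groups \cite{BM,Ka}. Our resolvent computation is modelled on subordination for free Brownian motion \cite{Bi} and on the formulas for products of resolvents in \cite{CErS}.

\begin{remark}
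Theorem \ref{main} leaves open whether $H^n(\M,K(H))=0$ when $n\geq3$ and $\M$ is a factor of type $II_1$. Our argument recovers a derivation from its restriction to a corner (Example \ref{ex2}), and we have no substitute for this step for multilinear maps.
\end{remark}

\section{Preliminaries}\label{preliminaries}

We refer to \cite{SS} for the cohomology of operator algebras. All $C^*$-algebras and representations are unital. The letter $C$ denotes absolute constants, which may change from line to line.

For a Banach bimodule $X$ over a $C^*$-algebra $A$, let $C^n(A,X)$ be the space of bounded $n$-linear maps $A^n\to X$, with $C^0(A,X)=X$. The coboundary is
\begin{multline*}
\partial\phi(x_1,\dots,x_{n+1})=x_1\phi(x_2,\dots,x_{n+1})
+\sum_{j=1}^n(-1)^j\phi(x_1,\dots,x_jx_{j+1},\dots,x_{n+1})\\
+(-1)^{n+1}\phi(x_1,\dots,x_n)x_{n+1}.
\end{multline*}
Thus $\partial a(x)=xa-ax$, and the $1$-cocycles are the bounded derivations. For a projection $p\in A$, we write $\phi_p$ for the restriction of $p\phi(\cdot)p$ to $pAp$. Clearly $(\partial\phi)_p=\partial(\phi_p)$.

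The amplifications to $M_k(A)$ of a cochain $\phi$ with values in $B(H)$, and of a scalar $n$-linear form $\Phi$, are
\begin{align*}
\phi^{(k)}(x_1,\dots,x_n)^{i_0i_n}&=\sum_{i_1,\dots,i_{n-1}}\phi(x_1^{i_0i_1},\dots,x_n^{i_{n-1}i_n}),\\
\Phi^{(k)}(x_1,\dots,x_n)&=\sum_{i_0,\dots,i_{n-1}}\Phi(x_1^{i_0i_1},\dots,x_n^{i_{n-1}i_0}).
\end{align*}
Scalar matrices may be moved from one argument to the next in these expressions. We put $\|\phi\|_{cb}=\sup_k\|\phi^{(k)}\|$.

Let $\nu$ be a countably supported probability measure on the isometries of $A$, and let $u_0,\dots,u_n$ be independent with law $\nu$. For $\phi\in C^n(A,X)$ set
\begin{align*}
\Theta_\nu\phi(x_1,\dots,x_n)&=\E\,u_0^*\phi(u_0x_1u_1^*,\dots,u_{n-1}x_nu_n^*)u_n,\\
P_\nu\phi(x_1,\dots,x_{n-1})&=\sum_{j=0}^{n-1}(-1)^j\E\,u_0^*\phi(u_0x_1u_1^*,\dots,u_{j-1}x_ju_j^*,u_j,x_{j+1},\dots,x_{n-1}).
\end{align*}
If one expands $\partial P_\nu\phi+P_\nu\partial\phi$ and uses $u_j^*u_j=1$, all terms cancel in pairs except for $\phi-\Theta_\nu\phi$. Hence, for a cocycle $\phi$,
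\begin{equation}\label{prism}
\phi=\Theta_\nu\phi+\partial P_\nu\phi,\qquad \|\Theta_\nu\phi\|\le\|\phi\|,\qquad\|P_\nu\phi\|\le n\|\phi\|.
\end{equation}

\begin{definition}
A norm closed $\M$-bimodule $X\subset B(H)$ is \emph{smooth} if $\|p_jap_j\|\to0$ for every $a\in X$ and every sequence of pairwise orthogonal projections $p_j\in\M$.
\end{definition}

The ideal $K(H)$ is smooth, and so are the smooth bimodules of \cite{GP}. When such an $X$ is under discussion, a dot denotes the image in $B(H)/X$.

We use the following known results.

\begin{enumerate}[(A)]
\item \cite{Ha} For every bounded bilinear form $V$ on a $C^*$-algebra there are states $f_1,\dots,f_4$ such that
\[
|V(x,y)|^2\le\|V\|^2\big(f_1(x^*x)+f_2(xx^*)\big)\big(f_3(y^*y)+f_4(yy^*)\big).
\]
\item \cite{CES} A completely bounded $n$-cocycle $\phi$ of a $C^*$-algebra into $B(H)$ has a bounded primitive. Passing to direct sums shows that its norm may be bounded by $\|\phi\|_{cb}$ times a constant depending only on $n$.
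\item \cite{CES}, \cite[Theorem 3.3.1]{BL} An operator bimodule over a $C^*$-algebra embeds isometrically, as a bimodule, in $B(H')$ for some representation of the algebra on a Hilbert space $H'$. This applies to the quotient $B(H)/X$.
\item (Rosenthal's lemma, see \cite{Di}) If $(f_j)$ is a bounded sequence in $\ell_\infty^*$ and $\eta>0$, then every infinite set of indices has an infinite subset $S$ such that $|f_j|(S\setminus\{j\})<\eta$ for all $j\in S$.
\item \cite{JKR} A bounded multilinear map $A^n\to B(H)$ extends, with the same norm, to a separately ultraweakly continuous map on $(A^{**})^n$.
\item \cite{Pf} A $W^*$-algebra is a Grothendieck space. Hence every bounded linear map from it into the weakly compactly generated space $K(H)$ is weakly compact.
\end{enumerate}

\section{Applications to derivations and homomorphisms}\label{applications}

\subsection{Applications to the Calkin algebra}

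We first answer the question from the Introduction.

\begin{corollary}\label{calkin}
Let $\M$ be any $W^*$-algebra acting on $H$. If a bounded linear map $\psi:\M\to B(H)$ satisfies \eqref{defect}, then there is $a\in B(H)$ such that $\psi(x)-[a,x]\in K(H)$ for all $x\in\M$. Equivalently, every derivation $\M\to Q(H)$ with a bounded linear lifting is inner.
\end{corollary}

\begin{proof}
By Theorem \ref{main}(i), $\partial\psi=\partial\psi'$ for some $\psi'\in C^1(\M,K(H))$. Thus $\psi-\psi'$ is a derivation into $B(H)$. Every such derivation is inner, by \cite[Theorem 1.1]{OA1} and \cite{Ki}.
\end{proof}

The next statement is a quantitative form of Popa's theorem.

\begin{corollary}
Let $\M$ be a factor of type $II_1$. For every $b\in B(H)$ there is $c\in\M'$ such that
\[
\|\dot b-\dot c\|\le C\sup\{\|[\dot b,\dot u]\|:\ u\in\M\text{ is unitary}\}.
\]
\end{corollary}

\begin{proof}
Apply \eqref{estimate} to $\psi=\partial b$. We obtain $a$ such that $\|a\|\le C\|\partial\dot b\|$ and $\partial(b-a)$ has compact values. By \cite{Po}, $b-a\in\M'+K(H)$. By the Russo--Dye theorem, $\|\partial\dot b\|$ is the supremum in the statement.
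\end{proof}

Since \eqref{estimate} applies to maps which are only approximately derivations, it also has a nonlinear consequence.

\begin{corollary}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $\M$ be a factor of type $II_1$, let $\pi:\M\to Q(H)$ be the canonical map, and let $\rho:\M\to Q(H)$ be a homomorphism with a bounded linear lifting. If $\|\rho-\pi\|\le\varepsilon_0$, then $\rho=s^{-1}\pi(\cdot)s$ for an invertible $s\in Q(H)$ with $\|s-1\|\le C\|\rho-\pi\|$.
\end{corollary}

\begin{proof}
Write $\rho-\pi=\dot\psi$ and $\varepsilon=\|\dot\psi\|$. Multiplicativity gives $\partial\dot\psi(x,y)=-\dot\psi(x)\dot\psi(y)$. So there is $a$ with $\|a\|\le C\varepsilon$ and $\|\dot\psi-\partial\dot a\|\le C\varepsilon^2$. For small $\varepsilon$, the homomorphism $\rho_1=(1+\dot a)\rho(\cdot)(1+\dot a)^{-1}$ has a bounded linear lifting and satisfies $\|\rho_1-\pi\|\le C\varepsilon^2\le\varepsilon/2$. On iterating, the products of the elements $1+\dot a$ converge to the required $s$.
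\end{proof}

\subsection{Applications to smooth bimodules}

The theorem of Galatan and Popa has the following counterpart in degree two.

\begin{corollary}\label{smooth}
Let $X\subset B(H)$ be a smooth $\M$-bimodule. Every separately normal cocycle in $C^2(\M,X)$ is the coboundary of an element of $C^1(\M,X)$. If $\M$ is a factor, normality is not needed and $H^2(\M,X)=0$.
\end{corollary}

This is proved together with Theorem \ref{main}.

\section{The outline of the proof of Theorem \ref{main}}\label{outline}

A cochain with compact values is small on suitable corners of $\M$ (Lemma \ref{corner}). The following two examples show how this is used. In an infinite factor, one isometry moves the whole algebra into a corner.

\begin{example}\label{ex1}
Let $\M$ be an infinite factor and let $X$ be smooth. Every cocycle $\phi\in C^n(\M,X)$ equals $\phi'+\partial\psi$, where $\phi'$ and $\psi$ take values in $X$, $\|\phi'\|\le\|\phi\|/2$ and $\|\psi\|\le n\|\phi\|$. If $\phi$ is separately normal, so is $\phi'$.
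\end{example}

\begin{proof}
Take isometries $s_j\in\M$ with pairwise orthogonal range projections $p_j$. If $\nu$ is the point mass at $s_j$, then $\|\Theta_\nu\phi\|=\|\phi_{p_j}\|$. This tends to zero by Lemma \ref{corner}, and \eqref{prism} applies.
\end{proof}

In a factor of type $II_1$ the algebra is a large matrix algebra over the corner, and amplification may increase the norm of a cochain. For derivations it does not do so by more than a constant.

\begin{example}\label{ex2}
Let a factor $\M$ of type $II_1$ be represented on $H$, not necessarily normally. Let $(e_{ij})$ be a finite unital system of matrix units in $\M$ and put $p=e_{11}$. If $a\in B(H)$ commutes with all $e_{ij}$, then $\|\partial a\|\le C\|(\partial a)_p\|$.
\end{example}

\begin{proof}
By Lemma \ref{uniform} there is $b\in B(pH)$ such that $\|b\|\le C\|(\partial a)_p\|$ and $pap-b$ commutes with $p\M p$. Then $a-\sum_ie_{i1}be_{1i}$ commutes with $p\M p$ and with all $e_{ij}$, hence with $\M$. So $\|\partial a\|\le2\|b\|$.
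\end{proof}

To prove \eqref{estimate}, we approximate $\psi$ by an inner derivation on a corner where $\partial\psi$ is small. We then apply Example \ref{ex2} in a representation of the quotient $B(H)/X$. For a general $\M$, a finite central partition reduces the problem to factors, up to a small error.

Most of the work lies in Lemma \ref{uniform}. We replace a cocycle by one which is harmonic for a random walk and show that the latter is completely bounded. To this end we evaluate it on resolvents of a large matrix over $\M$, and add to this matrix many small random perturbations. After a suitable drift, the mean value of the cocycle is conserved. The process ends when the imaginary part of the matrix has almost reduced to a single diagonal entry. At that moment only one entry of each resolvent is involved, and the ordinary norm of the cocycle gives the bound.

\section{The proof of Theorem \ref{main}}\label{proof}

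The proof is divided into lemmas. We begin with the fact used in Example \ref{ex1}.

\begin{lemma}\label{corner}
Let $X$ be smooth, let $\theta\in C^n(\M,B(H))$ and let $p_j\in\M$ be pairwise orthogonal projections. Then $\limsup_j\|\theta_{p_j}\|\le\|\dot\theta\|$.
\end{lemma}

\begin{proof}
Let $(f_j)$ be a bounded sequence in $\ell_\infty^*$ with $\limsup_j|f_j(\alpha)|\le c\|\alpha\|$ for all $\alpha$. For $S$ as in (D) and $j\in S$, we have $|f_j(1_{\{j\}})|\le|f_j(1_S)|+\eta$. Therefore $\limsup_j|f_j(1_{\{j\}})|\le c$.

Take contractions $x_{1j},\dots,x_{nj}\in p_j\M p_j$ and vectors $\xi_j,\eta_j\in p_jH$ of norm at most one. Define $n$-linear forms on $\ell_\infty$ by
\[
F_j(\alpha_1,\dots,\alpha_n)=\Big\langle\theta\Big(\sum_l\alpha_1(l)x_{1l},\dots,\sum_l\alpha_n(l)x_{nl}\Big)\xi_j,\eta_j\Big\rangle.
\]
By smoothness, $\limsup_j|F_j(\alpha_1,\dots,\alpha_n)|\le\|\dot\theta\|\prod_i\|\alpha_i\|$. Applying the first paragraph to one variable after another, we get $\limsup_j|F_j(1_{\{j\}},\dots,1_{\{j\}})|\le\|\dot\theta\|$. This is the assertion.
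\end{proof}

\begin{definition}
A \emph{system} $(A,\tau,\mu,m)$ consists of the following.
\begin{enumerate}[(a)]
\item A $C^*$-algebra $A$ with a tracial state $\tau$ such that $\dim L_2(A,\tau)=\infty$.
\item A symmetric probability measure $\mu$ whose support is a countable group $\Gamma$ of unitaries with dense span in $A$, such that
\begin{equation}\label{dixmier}
\lim_{l\to\infty}\Big\|\int uxu^*\,d\mu^{*l}(u)-\tau(x)1\Big\|=0,\qquad x\in A.
\end{equation}
\item A weak$^*$ cluster point $m\in\ell_\infty(\Gamma)^*$ of the measures $\nu_l=\frac1l\sum_{j=1}^l\mu^{*j}$.
\end{enumerate}
\end{definition}

The mean $m$ is symmetric and $\mu*m=m*\mu=m$. Integration against $m$ commutes with integration against $\mu$. By \eqref{dixmier},
\begin{equation}\label{self}
\int f(wxw^*)\,dm(w)=\tau(x)f(1),\qquad f\in A^*.
\end{equation}
A system on $A$ gives a system on $M_k(A)$: use the normalized trace, and replace $w$ by $\gamma\otimes w$, where $\gamma$ is an independent uniformly distributed signed permutation matrix.

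The next construction follows a familiar pattern, compare \cite{HK}.

\begin{lemma}\label{walk}
Every countable subset of a factor $\M$ of type $II_1$ lies in a $C^*$-subalgebra $A$ which carries a system.
\end{lemma}

\begin{proof}
Say that $\nu$ is $\varepsilon$-good for a set $S$ if $\|\int uxu^*d\nu(u)-\tau(x)1\|\le\varepsilon$ for all $x\in S$. By the Dixmier approximation theorem, every finite $S$ has a finitely supported $\varepsilon$-good measure on the unitary group. Convolving with the reflected measure makes it symmetric. Hence there is a countable group $\Gamma=\{g_1,g_2,\dots\}$ of unitaries whose span is infinite dimensional and contains the given set, and which supports such measures for all finite $S\subset\Gamma$ and all $\varepsilon>0$. Let $A$ be the closed span of $\Gamma$.

Choose increasing integers $l_j$ with $(1-2^{1-j})^{l_j}\le1/j$. Suppose that finitely supported measures $\mu_1,\dots,\mu_{j-1}$ are defined. Let $S_j$ consist of the elements $hg_ih^{-1}$, where $i\le j$ and $h$ is a product of at most $l_j$ elements from their supports. Take a finitely supported symmetric $\mu_j'$ on $\Gamma$ which is $1/j$-good for $S_j$, and put
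\[
\mu_j=\Big(1-\frac1j\Big)\mu_j'+\frac1{2j}\big(\delta_{g_j}+\delta_{g_j^{-1}}\big),\qquad \mu=\sum_j2^{-j}\mu_j.
\]
The measure $\mu_j$ is $3/j$-good for $S_j$. Let $i\le j$ and average $g_i$ by $\mu$ successively $l_j$ times. With probability at least $1-1/j$, some step uses a measure $\mu_{j'}$ with $j'\geq j$. The first such step acts on elements of $S_j\subset S_{j'}$, and later steps do not increase the error. So $\mu^{*l}$ is $5/j$-good for $g_i$ whenever $l\geq l_j$. This proves \eqref{dixmier}.
\end{proof}

Fix a system. A bounded form $\Phi(x_1,\dots,x_p)$ on $A$ is \emph{harmonic in the gap} $(j,j+1)$ if
\[
\Phi(\dots,x_j,x_{j+1},\dots)=\int\Phi(\dots,x_ju^*,ux_{j+1},\dots)\,d\mu(u).
\]
The gap $(p,1)$ is treated in the same way, with $x_pu^*$ and $ux_1$. Amplification to $M_k(A)$ preserves harmonicity.

The following lemma is a version of the double ergodicity theorems of Kaimanovich \cite{Ka} and of Das and Peterson \cite{DP}.

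\begin{lemma}\label{two}
If a bounded bilinear form $V$ is harmonic in both gaps, then $V(x,y)=\tau(xy)V(1,1)$.
\end{lemma}

\begin{proof}
The value $V(x,y)$ is the mean of $V(vxw^*,wyv^*)$ for independent $v,w$ of law $\mu^{*l}$. By (A), the Cauchy--Schwarz inequality and \eqref{dixmier}, we get $|V(x,y)|\le2\|V\|\|x\|_2\|y\|_2$. So $V(x,y)=\tau(xS(y))$ for a bounded map $S:A\to L_2(A,\tau)$. Harmonicity means that
\[
S(y)=\int u^*S(uy)\,d\mu(u)=\int S(yu)u^*\,d\mu(u).
\]
Put $a_l=\int\|S(w)\|_2^2\,d\mu^{*l}(w)$. The first identity gives
\[
\iint\|S(uw)-uS(w)\|_2^2\,d\mu(u)\,d\mu^{*l}(w)=a_{l+1}-a_l.
\]
Thus $(a_l)$ is increasing and bounded, and the left side tends to zero. For $u\in\Gamma$, the second identity gives
\[
S(u)-uS(1)=\int\big(S(uw)-uS(w)\big)w^*\,d\mu^{*l}(w)\longrightarrow0.
\]
Hence $S(y)=yS(1)$ and $V(x,y)=V(xy,1)$. Finally, $V(x,1)$ is the mean of $V(ux,u^*)=V(uxu^*,1)$, so $V(x,1)=\tau(x)V(1,1)$ by \eqref{dixmier}.
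\end{proof}

For $i<j$, the \emph{$(i,j)$-contraction} of a form $\Phi$ is
\[
\int\Phi(\dots,awb,x_{i+1},\dots,x_{j-1},cw^*d,\dots)\,dm(w),
\]
where $awb$ and $cw^*d$ occupy the places $i$ and $j$.

\begin{lemma}\label{contraction}
\begin{enumerate}[(i)]
\item If $\Phi$ is harmonic in all gaps between the places $i$ and $j$, then its $(i,j)$-contraction, as a form in $(b,x_{i+1},\dots,x_{j-1},c)$, is harmonic in all gaps. If $j=i+1$, the contraction equals $\tau(bc)\Phi(\dots,a,d,\dots)$.
\item $\int|\tau(wx)|^2\,dm(w)=0$ for every $x\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The inner gaps inherit harmonicity from $\Phi$. The gap between $c$ and $b$ is harmonic because $m*\mu=m$. For $j=i+1$, apply Lemma \ref{two} and note that the value at $b=c=1$ is $\Phi(\dots,a,d,\dots)$.

(ii). The form $(b,c)\mapsto\int\tau(wb)\tau(cw^*)\,dm(w)$ is harmonic in both gaps, so it equals $\lambda\tau(bc)$. Thus $\int|\tau(wb)|^2dm(w)=\lambda\|b\|_2^2$. Bessel's inequality for $k$ orthonormal elements of $A$ gives $k\lambda\le1$. Since $k$ is arbitrary, $\lambda=0$.
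\end{proof}

We call a bounded form a \emph{closed chain} if it is trilinear and harmonic in all three gaps. We call a bounded $p$-linear form an \emph{open chain} if it is harmonic in the gaps $(1,2),\dots,(p-1,p)$ and its $(i,j)$-contractions vanish for $j\geq i+2$.

We now introduce the random perturbations. Let $\sigma=(zw+\bar zw^*)/\sqrt2$, where $z$ is uniform on the fourth roots of unity and $w$ is distributed according to $m$. A bounded linear function of $\sigma$ has mean zero. For a bounded bilinear form $V$, the mean of $V(\sigma,\sigma)$ is $\int V(w,w^*)\,dm(w)$. Given copies $\sigma_1,\dots,\sigma_\ell$, let $\E$ be the iterated mean in which $\sigma_\ell$ is integrated first and $\sigma_1$ last. We never change this order.

Let $E=\mathrm{id}\otimes\tau:M_q(A)\to M_q(\mathbb C)$. Fix a diagonal matrix $J\in M_q(\mathbb C)$ with entries $\pm1$, and put $\cS(y)=JE(y)J$. Let $T\in M_q(A)$ be invertible, let $G=T^{-1}$ and let $t>0$. Assume that
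\begin{equation}\label{dissipative}
\im T\quad\text{and}\quad\im\big(T+t\cS(G)\big)\quad\text{are positive and invertible.}
\end{equation}
With $\delta=(t/\ell)^{1/2}$, define for $0\le r\le\ell$ and $L\in M_q(A)$
\[
R_r=\big(T+r\delta^2\cS(G)-\delta J(\sigma_1+\dots+\sigma_r)\big)^{-1},\qquad L(r)=L-r\delta^2\cS(GLG).
\]
Note that $R_0=G$ and that $L(\ell)$ does not depend on $\ell$.

\begin{lemma}\label{flow}
\begin{enumerate}[(i)]
\item For every $f\in M_q(A)^*$, we have $\E f(R_\ell)\to f(G)$ as $\ell\to\infty$.
\item Let $\Phi$ be a $p$-linear chain, let $L_1,\dots,L_p\in M_q(A)$, and put
\[
F_r=\Phi^{(q)}\big(R_rL_1(r),\dots,R_rL_p(r)\big).
\]
For an open chain, the last factor $L_p(r)$ is to be replaced by $L_p$. Then $\E F_\ell\to F_0$ as $\ell\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The implied constants below do not depend on $r$, $\ell$ or the values of the $\sigma_j$. By \eqref{dissipative} and convexity, the $R_r$ are uniformly bounded. Writing $R=R_r$ and $\sigma=\sigma_{r+1}$, we have
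\begin{equation}\label{taylor}
R_{r+1}=R+\delta RJ\sigma R+\delta^2Y+O(\delta^3),\qquad Y=RJ\sigma RJ\sigma R-R\cS(G)R.
\end{equation}
Put $D_r=E(R_r-G)$. By \eqref{self}, the weak mean of $Y$ over $\sigma$ is $RJD_rJR$. Each entry of $E(RJ\sigma R)$ has the form $\tau(\sigma x)$, so its mean square vanishes by Lemma \ref{contraction}(ii). In the Hilbert--Schmidt norm we obtain
\[
\E\|D_{r+1}\|^2\le\big(1+O(\delta^2)\big)\E\|D_r\|^2+O(\delta^3).
\]
Since $D_0=0$ and $\ell\delta^2=t$, it follows that
\begin{equation}\label{conc1}
\E\|E(R_r-G)\|^2=O(\delta).
\end{equation}
Apply this to $\left(\begin{smallmatrix}T&-\kappa L\\0&T\end{smallmatrix}\right)$ and $J\oplus J$, with $\kappa>0$ so small that \eqref{dissipative} still holds. The upper right corner of the corresponding resolvent is $\kappa R_rL(r)R_r$. Hence
\begin{equation}\label{conc2}
\E\big\|E\big(R_rL(r)R_r-GLG\big)\big\|^2=O(\delta).
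\end{equation}

By \eqref{taylor} and \eqref{conc1}, $\E f(R_{r+1})-\E f(R_r)=O(\delta^{5/2})$. Summation over $r$ gives (i).

For (ii), expand $F_{r+1}-F_r$ by \eqref{taylor} and take the mean over $\sigma$. The terms of order $\delta$ vanish, and the terms containing $Y$ are $O(\delta^2\|D_r\|)$. There remain two kinds of terms of order $\delta^2$. The change of $L_j(r)$ gives
\[
-\delta^2\Phi^{(q)}\big(\dots,R\,\cS(GL_jG),RL_{j+1}(r),\dots\big).
\]
The other terms have one $\sigma$ in each of two places, so they are sums of contractions of $\Phi$. For the places $j$ and $j+1$, Lemma \ref{contraction}(i), applied entrywise, gives
\[
\delta^2\Phi^{(q)}\big(\dots,R\,\cS(RL_j(r)R),RL_{j+1}(r),\dots\big).
\]
In a closed chain any two places are cyclically adjacent, and the same formula holds for the gap $(3,1)$. In an open chain all other contractions vanish. By \eqref{conc2}, the two displayed terms cancel up to an error whose mean modulus is $O(\delta^{5/2})$. Summation over $r$ gives $\E F_\ell-F_0=O(\delta^{1/2})$.
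\end{proof}

We apply Lemma \ref{flow} to one particular matrix. Let $h=h^*$ and $\zeta$ belong to $M_k(A)$, and let $\omega=e^{2\pi i/3}$. Assume that
\begin{equation}\label{symmetry}
\text{the traces of words in $h,\zeta,\zeta^*$ are unchanged by $\zeta\mapsto\omega\zeta$.}
\end{equation}
Put $N=k+1$ and work with the system on $M_N(A)$, whose trace is again denoted by $\tau$. Let $e$ be the last diagonal matrix unit, and regard $h,\zeta$ as elements of $(1-e)M_N(A)(1-e)$. Take $q=2$ and
\[
T=\begin{pmatrix}i(1+e)-h&-\zeta\\-\zeta^*&i(1+e)+h\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Let $G_\pm=(i(1+e)\mp h)^{-1}$, so that $G_-=-G_+^*$. Since $G$ and $G_\pm$ are contractions, the resolvent identity gives
\begin{equation}\label{perturb}
\|G^{11}-G_+\|\le\|\zeta\|^2,\quad\|G^{22}-G_-\|\le\|\zeta\|^2,\quad\|G^{12}-G_+\zeta G_-\|\le\|\zeta\|^3.
\end{equation}
All entries of $G$ commute with $e$, and $G^{11}e=G^{22}e=e/(2i)$, $G^{12}e=G^{21}e=0$. Set
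\[
\beta=-\im\tau(G_\pm)=\tau(G_+^*G_+)+\frac1{4N},\qquad t=\frac{1-1/N}{\beta}.
\]
Then $1/2\le t\le(2+\|h\|)^2$. Denote the matrix units of $M_2(\mathbb C)$ by $f_{ab}$.

\begin{lemma}\label{absorb}
Suppose that $t\|\zeta\|^2\le1/(4N)$. Then \eqref{dissipative} holds, and there is $\lambda\in\mathbb C$ with $|\lambda|\geq1/13$ such that $L_{12}=(e+\lambda)f_{12}$ and $L_{21}=(e+\lambda)f_{21}$ satisfy
\[
L_{12}(\ell)=ef_{12},\qquad L_{21}(\ell)=ef_{21}.
\]
Moreover, $R=R_\ell$ satisfies
\begin{equation}\label{ward}
R^*eR\le-\im R,\qquad ReR^*\le-\im R,\qquad\|eRe\|\le1.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $\zeta$ by $\omega\zeta$ conjugates $T$ by $\mathrm{diag}(\omega,1)$. It multiplies $G^{12}$ by $\omega$ and $G^{21}$ by $\bar\omega$, and it fixes $G^{11}$ and $G^{22}$. On the other hand, $G$ is a norm limit of polynomials in $T,T^*$, so by \eqref{symmetry} this replacement does not change traces of products of $e$ and entries of $G$. Hence $E(G)$ is diagonal, and for every $\lambda$
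\[
\cS(GL_{12}G)=-\tau\big(G^{11}(e+\lambda)G^{22}\big)f_{12},\qquad
\cS(GL_{21}G)=-\tau\big(G^{22}(e+\lambda)G^{11}\big)f_{21}.
\]
By \eqref{perturb},
\[
\im\big(T+t\cS(G)\big)\geq1+e-t\beta-t\|\zeta\|^2\geq e+\frac1{2N}.
\]
This proves \eqref{dissipative} and shows that $\im(R^{-1})\geq e$. Since $-\im R=R^*\im(R^{-1})R=R\,\im(R^{-1})R^*$, the first two inequalities in \eqref{ward} follow. The first of them gives $\|eRe\|^2\le\|eRe\|$, which is the third.

Put $\Delta=1+t\tau(G^{11}G^{22})$. The formulas above give
\[
L_{ab}(\ell)=\Big(e+\lambda\Delta-\frac t{4N}\Big)f_{ab},\qquad a\ne b.
\]
We have $1+t\tau(G_+G_-)=(4+t)/(4N)$. By \eqref{perturb}, $\Delta$ differs from this number by at most $1/(2N)$. So we may take $\lambda=t/(4N\Delta)$, and $|\lambda|\geq t/(6+t)\geq1/13$.
\end{proof}

\begin{lemma}\label{three}
Every closed chain $\Phi$ satisfies $\Phi(x_1,x_2,x_3)=\tau(x_1x_2x_3)\Phi(1,1,1)$.
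\end{lemma}

\begin{proof}
In the situation of Lemma \ref{absorb}, apply Lemma \ref{flow}(ii) to the closed chain $\Phi^{(N)}$ and the matrices $L_{21},L_{12},L_{21}$. With $R=R_\ell$,
\[
F_\ell=\Phi^{(N)}(R^{12}e,R^{11}e,R^{22}e).
\]
This is the value of $\Phi$ at the last diagonal entries of $R^{12},R^{11},R^{22}$. By \eqref{ward}, $|F_\ell|\le\|\Phi\|$. Since $G^{12}e=0$, we have $F_0=\lambda^3\Phi^{(k)}(G^{12},G^{11},G^{22})$, where the entries of $G$ are compressed to $M_k(A)$. Thus
\[
|\Phi^{(k)}(G^{12},G^{11},G^{22})|\le13^3\|\Phi\|.
\]

Now fix any $h,\zeta\in M_k(A)$ satisfying \eqref{symmetry}. Apply the last inequality to the direct sums of $l$ copies of $h$ and of $l^{-2/3}\zeta$. For large $l$ the hypothesis of Lemma \ref{absorb} holds, because $t$ stays bounded and $N=lk+1$. The left side is $l$ times its value on one copy. By \eqref{perturb}, with $g_\pm=(i\mp h)^{-1}\in M_k(A)$,
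\[
l\,\big|l^{-2/3}\Phi^{(k)}(g_+\zeta g_-,g_+,g_-)+O(l^{-2})\big|\le13^3\|\Phi\|.
\]
Letting $l\to\infty$, we conclude that
\begin{equation}\label{vanish}
\Phi^{(k)}(g_+\zeta g_-,g_+,g_-)=0.
\end{equation}

Let $y\in A$, let $u_1,u_2,u_3\in A$ be unitary and put $u=\mathrm{diag}(u_1,u_2,u_3)$. Let $h_0\in M_3(\mathbb C)$ be self-adjoint and put $\gamma_\pm=(i\mp h_0)^{-1}$. Choose $\zeta_0\in M_3(\mathbb C)$ so that $\gamma_+\zeta_0\gamma_-$ is the matrix unit $e_{31}$. The elements
\[
h=u^*h_0u\oplus h_0\oplus h_0,\qquad\zeta=u^*\zeta_0yu\oplus\omega\zeta_0y\oplus\omega^2\zeta_0y
\]
satisfy \eqref{symmetry}, since multiplying $\zeta$ by $\omega$ permutes the three summands up to unitary conjugation. As $\omega+\omega^2=-1$, equation \eqref{vanish} reads
\[
\sum_{j=1}^3\gamma_+^{1j}\gamma_-^{j3}\big(\Phi(u_3^*yu_1,u_1^*u_j,u_j^*u_3)-\Phi(y,1,1)\big)=0.
\]
Take $h_0=(\kappa B)^{-1}$, where $B=\left(\begin{smallmatrix}2&1&0\\1&2&1\\0&1&2\end{smallmatrix}\right)$. Then $\gamma_\pm=\mp\kappa B+O(\kappa^2)$. Divide by $\kappa^2$ and let $\kappa\to0$. Only the term $j=2$ survives, so
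\[
\Phi(u_3^*yu_1,u_1^*u_2,u_2^*u_3)=\Phi(y,1,1).
\]
The case $u_1=u_2=u_3$ and \eqref{dixmier} show that the right side is $\tau(y)\Phi(1,1,1)$. This proves the lemma when $x_2,x_3$ are unitary, and the general case follows by linearity.
\end{proof}

Let $A$ be represented on $H$. We call $\phi\in C^n(A,B(H))$ \emph{harmonic} if, for each $f\in B(H)_*$, the form
\[
V_f(x_0,\dots,x_{n+1})=f\big(x_0\phi(x_1,\dots,x_n)x_{n+1}\big)
\]
is harmonic in the gaps $(0,1),\dots,(n,n+1)$. Means of operators are taken in the ultraweak sense.

\begin{lemma}\label{cb}
Let $n\in\{1,2\}$ and let $\phi\in C^n(A,B(H))$ be a harmonic cocycle. Put $v=\phi(1,\dots,1)$ and suppose that $\int wvw^*\,dm(w)=0$. Then $\|\phi\|_{cb}\le C\|\phi\|$.
\end{lemma}

\begin{proof}
If $n=1$, then $v=0$. If $n=2$, the cocycle identity gives $\phi(x,1)=xv$ and $\phi(1,y)=vy$.

We claim that each $V_f$ is an open chain. By Lemma \ref{contraction}(i), an $(i,i+2)$-contraction is a closed chain in $(b,x_{i+1},c)$. Its value at $(1,1,1)$ has the form $\int f(a'wvw^*d')\,dm(w)=0$. So it vanishes by Lemma \ref{three}. For $n=2$ it remains to consider the $(0,3)$-contraction. The identity
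\[
wb\,\phi(x,y)=\phi(wbx,y)-\phi(wb,xy)+\phi(wb,x)y
\]
expresses it through three $(1,3)$-contractions, so it vanishes too. This proves the claim.

The hypotheses pass to $\phi^{(N)}$, so the claim holds on $M_N(A)$ as well. Let $h\in M_k(A)$ be a self-adjoint unitary and use Lemma \ref{absorb} with $\zeta=0$. Then all $R_r$ are diagonal in $M_2$. Take unit vectors $\xi,\eta\in H^k\subset H^N$. Apply Lemma \ref{flow}(ii) to the open chain
\[
\big\langle x_0\phi^{(N)}(x_1,\dots,x_n)x_{n+1}\xi,\eta\big\rangle,
\]
with the matrices $L_{12},L_{21},f_{11}$ if $n=1$, and $L_{12},L_{21},L_{12},f_{21}$ if $n=2$. For $n=2$ and $R=R_\ell$ we get
\begin{align*}
F_0&=\lambda^3\big\langle g_+\phi^{(k)}(g_-,g_+)g_-\xi,\eta\big\rangle,\qquad g_\pm=(i\mp h)^{-1}=-\tfrac12(i\pm h),\\
F_\ell&=\big\langle\phi^{(N)}(eR^{22}e,eR^{11}e)\,eR^{22}\xi,\ e(R^{11})^*\eta\big\rangle.
\end{align*}
The arguments of $\phi^{(N)}$ in $F_\ell$ have a single nonzero entry. By \eqref{ward},
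\[
|F_\ell|\le\|\phi\|\,\big(-\im\langle R^{22}\xi,\xi\rangle\big)^{1/2}\big(-\im\langle R^{11}\eta,\eta\rangle\big)^{1/2}.
\]
The Cauchy--Schwarz inequality and Lemma \ref{flow}(i) give $\limsup_\ell|\E F_\ell|\le\|\phi\|$. Hence $|F_0|\le\|\phi\|$. Since $|\lambda|\geq1/13$ and $\|g_\pm^{-1}\|=\sqrt2$, we obtain
\[
\|\phi^{(k)}(i-h,i+h)\|\le C\|\phi\|.
\]
For $n=1$ the same computation gives $\|\phi^{(k)}(i-h)\|\le C\|\phi\|$.

Put $\phi_1=\phi$ if $n=1$, and $\phi_1(x,y)=\phi(x,y)-xvy$ if $n=2$. Then $\|\phi-\phi_1\|_{cb}\le\|\phi\|$, and $\phi_1$ vanishes when an argument is scalar. Therefore $\|\phi_1^{(k)}(h,\dots,h)\|\le C\|\phi\|$ for all $k$ and all self-adjoint unitaries $h\in M_k(A)$. Given unitaries $u_1,u_2,u_3\in M_k(A)$, take
\[
h=\big((\tfrac23-\delta_{ab})u_a^*u_b\big)_{a,b=1}^3\in M_{3k}(A).
\]
For $n=1$, the $(1,2)$ block of $\phi_1^{(3k)}(h)$ is $\frac23\phi_1^{(k)}(u_1^*u_2)$. For $n=2$, the $(1,3)$ block of $\phi_1^{(3k)}(h,h)$ is $\frac49\phi_1^{(k)}(u_1^*u_2,u_2^*u_3)$. The Russo--Dye theorem completes the proof.
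\end{proof}

\begin{lemma}\label{uniform}
Let a factor $\M$ of type $II_1$ be represented on $H$, not necessarily normally.
\begin{enumerate}[(i)]
\item For $n\in\{1,2\}$, every cocycle $\phi\in C^n(\M,B(H))$ has a primitive of norm at most $C\|\phi\|$.
\item For every $\psi\in C^1(\M,B(H))$ there is $a\in B(H)$ with $\|a\|\le C\|\psi\|$ and $\|\psi-\partial a\|\le C\|\partial\psi\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Let $A\subset\M$ carry a system. Apply \eqref{prism} on $A$ with the measures $\nu_l$, and take a pointwise ultraweak cluster point. This gives $\phi|_A=\phi_0+\partial\psi_0$, where $\|\phi_0\|\le\|\phi\|$ and $\|\psi_0\|\le2\|\phi\|$. The averaging operations in different gaps commute, and $\|\mu*\nu_l-\nu_l\|\le2/l$. Hence $\phi_0$ is a harmonic cocycle.

If $n=2$, put $v_0=\int w\phi_0(1,1)w^*dm(w)$. Then $\int uv_0u^*d\mu(u)=v_0$. So $(x,y)\mapsto xv_0y$ is harmonic, and it is the coboundary of $x\mapsto xv_0$. After subtracting it, we may apply Lemma \ref{cb}. For $n=1$ that lemma applies directly. By (B), $\phi|_A$ has a primitive of norm at most $C\|\phi\|$.

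By Lemma \ref{walk}, the algebras $A$ form a directed family with union $\M$. A pointwise ultraweak limit of the primitives, along an ultrafilter refining the order, is a primitive on $\M$.

(ii). By (i), there is $\psi'$ with $\partial\psi'=\partial\psi$ and $\|\psi'\|\le C\|\partial\psi\|$. Apply (i) to the derivation $\psi-\psi'$, and use $\|\partial\psi\|\le3\|\psi\|$.
\end{proof}

We can now prove the estimate \eqref{estimate}, for an arbitrary smooth bimodule.

\begin{lemma}\label{essential}
Let $\M$ be a factor of type $II_1$, let $X$ be smooth and let $\psi\in C^1(\M,B(H))$. There is $a\in B(H)$ with $\|a\|\le C\|\dot\psi\|$ and $\|\dot\psi-\partial\dot a\|\le C\|\partial\dot\psi\|$.
\end{lemma}

\begin{proof}
Fix $\alpha>\|\dot\psi\|$ and $\varepsilon>\|\partial\dot\psi\|$. We first find $a$ such that
\begin{equation}\label{step}
\|\dot a\|\le C\alpha,\qquad\|\dot\psi-\partial\dot a\|\le C\varepsilon.
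\end{equation}
Apply Lemma \ref{corner} to $\psi$, to $\partial\psi$ and to pairwise orthogonal projections of traces $2^{-j}$. We obtain a finite unital system of matrix units $(e_{ij})$ such that $p=e_{11}$ satisfies $\|\psi_p\|\le\alpha$ and $\|\partial\psi_p\|\le\varepsilon$. Lemma \ref{uniform}(ii), applied to $p\M p$, gives $b\in B(pH)$ with
\[
\|b\|\le C\alpha,\qquad\|\psi_p-\partial b\|\le C\varepsilon.
\]
Let $\Lambda$ be a finite group of unitaries with the same span as the $e_{ij}$. For an element $y$ and a $1$-cochain $\theta$ put
\[
\mathcal E(y)=\frac1{|\Lambda|}\sum_{u\in\Lambda}u^*yu,\qquad I(\theta)=\frac1{|\Lambda|}\sum_{u\in\Lambda}u^*\theta(u).
\]
Then $\mathcal E$ is a contractive projection and $I(\partial y)=y-\mathcal E(y)$. Define
\[
a_1=I(\psi),\qquad a=a_1+\sum_ie_{i1}(b-pa_1p)e_{1i}.
\]
We have $pap=b$ and $\mathcal E(a-a_1)=a-a_1$.

By (C), we may regard $B(H)/X$ as a subbimodule of some $B(H')$. There the sum defining $\dot a-\dot a_1$ is block diagonal. Since $\|\dot a_1\|\le\alpha$, we get $\|\dot a\|\le C\alpha$. The cochain $\theta=\dot\psi-\partial\dot a$ satisfies
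\[
\|\partial\theta\|\le\varepsilon,\qquad\|\theta_p\|\le C\varepsilon,\qquad I(\theta)=\mathcal E(\dot a_1).
\]
By Lemma \ref{uniform}(ii), there is $y\in B(H')$ with $\|\theta-\partial y\|\le C\varepsilon$. Applying $I$ gives $\|\mathcal E(\dot a_1)-(y-\mathcal E(y))\|\le C\varepsilon$. Applying $\mathrm{id}-\mathcal E$ to this difference gives $\|y-\mathcal E(y)\|\le C\varepsilon$. So we may replace $y$ by $\mathcal E(y)$, and assume that $y$ commutes with all $e_{ij}$. Now $\|(\partial y)_p\|\le\|\theta_p\|+C\varepsilon\le C\varepsilon$. By Example \ref{ex2}, $\|\partial y\|\le C\varepsilon$. Hence $\|\theta\|\le C\varepsilon$, and \eqref{step} is proved.

We may assume that $\dot\psi\ne0$. If $\partial\dot\psi\neq0$, take $\alpha=2\|\dot\psi\|$ and $\varepsilon=2\|\partial\dot\psi\|$. If $\partial\dot\psi=0$, choose $\varepsilon$ so that $\|\dot\psi-\partial\dot a\|\le\|\dot\psi\|/2$, and repeat with $\psi-\partial a$. The corrections form a norm convergent series in $B(H)/X$, whose sum implements $\dot\psi$ and has norm at most $C\|\dot\psi\|$. In both cases, choose a lifting $a$ with $\|a\|\le2\|\dot a\|$.
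\end{proof}

Two more lemmas deal with the center. If $z_1,\dots,z_k$ are central projections with sum $1$ and $\nu$ is the law of $\sum_j\pm z_j$ with independent random signs, then
\begin{equation}\label{pinch}
\Theta_\nu\phi(x_1,\dots,x_n)=\sum_j\phi_{z_j}(z_jx_1,\dots,z_jx_n).
\end{equation}

\begin{lemma}\label{normal}
Every cocycle $\phi\in C^n(\M,K(H))$ equals $\phi'+\partial\psi$, where $\phi'$ and $\psi$ have compact values, $\phi'$ is separately normal, $\|\phi'\|\le\|\phi\|$ and $\|\psi\|\le n\|\phi\|$.
\end{lemma}

\begin{proof}
Let $\M^{**}$ act on $H$ by the normal extension of the given representation. The extension $\tilde\phi$ from (E) is a cocycle, by separate continuity. The ultraweakly continuous extension of a weakly compact map $\M\to K(H)$ takes values in $K(H)$. Using (F) in one variable after another, we see that $\tilde\phi$ has compact values.

Let $z\in\M^{**}$ be the central projection for which $x\mapsto zx$ is a normal isomorphism of $\M$ onto $z\M^{**}$. Then $1-z$ acts as zero on $H$. Apply \eqref{prism} and \eqref{pinch} to $\tilde\phi$ and the partition $z,1-z$, and restrict to $\M$. The resulting cocycle $\phi'(x_1,\dots,x_n)=\tilde\phi(zx_1,\dots,zx_n)$ is separately normal.
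\end{proof}

\begin{lemma}\label{center}
Let $X$ be smooth, let $\phi\in C^n(\M,X)$ be separately normal and let $\varepsilon>0$. There is a finite partition of $1$ into central projections $z$, each of which either is minimal in the center or satisfies $\|\phi_z\|\le\varepsilon$.
\end{lemma}

\begin{proof}
By compactness of the Stone space, it suffices to find such a $z$ in each ultrafilter $\mathcal U$ of central projections. Suppose that $\mathcal U$ contains none. As it contains no minimal projection, its infimum is zero.

Given $z\in\mathcal U$, choose contractions $x_i\in z\M$ and unit vectors $\xi,\eta\in zH$ with $|\langle\phi(x_1,\dots,x_n)\xi,\eta\rangle|>\varepsilon$. By separate normality, we can multiply $x_1,\dots,x_n,\xi,\eta$, one at a time, by complements of elements of $\mathcal U$ and keep this inequality. So there is $z'\in\mathcal U$ with $z'\le z$ and $\|\phi_{z-z'}\|>\varepsilon$. Repeating this, we obtain pairwise orthogonal projections $p_j$ with $\|\phi_{p_j}\|>\varepsilon$. Since $\dot\phi=0$, this contradicts Lemma \ref{corner}.
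\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{smooth}]
Part (iii) is Lemma \ref{essential} with $X=K(H)$.

Let $X$ be smooth and let $\phi\in C^n(\M,X)$ be a nonzero separately normal cocycle. Assume that $n=2$, or that no direct summand of $\M$ is a factor of type $II_1$. We claim that
\begin{equation}\label{halve}
\phi=\phi'+\partial\psi,\qquad\|\phi'\|\le\tfrac12\|\phi\|,\qquad\|\psi\|\le C_n\|\phi\|,
\end{equation}
where $\phi'$ and $\psi$ take values in $X$ and $\phi'$ is separately normal.

Apply Lemma \ref{center} with $\varepsilon=\|\phi\|/2$. By \eqref{prism} and \eqref{pinch}, we may replace $\phi$ by the direct sum of the cocycles $\phi_z$. The norm of a direct sum is the maximum of the norms, so each $\phi_z$ may be treated separately, with values in the smooth bimodule $zXz$. If $\|\phi_z\|\le\varepsilon$, there is nothing to do. Otherwise $z\M$ is a factor, and there are three cases.

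(a). If $z\M$ is infinite, apply Example \ref{ex1}.

(b). If $z\M$ is finite dimensional, let $\Lambda$ be a finite group of unitaries spanning it. Then $|\Lambda|^{-1}\sum_{u\in\Lambda}u^*\phi_z(u,x_1,\dots,x_{n-1})$ is a primitive of $\phi_z$ of norm at most $\|\phi\|$.

(c). If $z\M$ is of type $II_1$, then $n=2$. By Lemma \ref{uniform}(i), $\phi_z=\partial\psi_z$, where $\psi_z\in C^1(z\M,B(zH))$ and $\|\psi_z\|\le C\|\phi\|$. Since $\partial\dot\psi_z=0$, Lemma \ref{essential} gives $a$ with $\|a\|\le C\|\phi\|$ such that $\psi_z-\partial a$ takes values in $zXz$. This is a primitive of $\phi_z$ of norm at most $C\|\phi\|$.

This proves \eqref{halve}. On iterating it, we obtain a norm convergent series of cochains with values in $X$. Its sum is a primitive of $\phi$ of norm at most $2C_n\|\phi\|$. Normality was used only in Lemma \ref{center}, which is not needed for a factor. This proves Corollary \ref{smooth}. For $X=K(H)$, Lemma \ref{normal} removes the assumption of normality, and parts (i) and (ii) of Theorem \ref{main} follow.
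\end{proof}

\end{document}
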